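\documentclass[12pt,a4paper]{article}

\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\Circ}{\mathrm{Circ}}
\newcommand{\bsd}{\beta_{\mathrm{sd}}}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\nlra}{\nleftrightarrow}

\title{Continuity of the phase transitions\\ of the Ashkin--Teller model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
On the square lattice, the Ashkin--Teller model with couplings $0<J<U$ has two phase transitions: the product of the two Ising spins orders first, and the spins themselves order at a strictly lower temperature. Neither transition curve is self-dual, and no exact solution is known on them. We prove that both transitions are continuous for all $0<J<U$, as predicted in physics since the 1970s. On both curves, correlations obey power-law bounds and the random-cluster representation satisfies box-crossing estimates, uniformly in the boundary conditions. We also show that the free and wired random-cluster measures coincide for all $0<J<U$, so that there is no first-order transition anywhere in this regime.

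The proofs rest on a Lee--Yang property of the associated staggered six-vertex model. We use it to compare the maximal boundary conditions with an arbitrarily weak field on an arbitrarily rough curve.
\end{abstract}

\section{Introduction}
\label{sec:intro}

The Ashkin--Teller (AT) model~\cite{AT43} assigns two Ising spins $\tau_v,\tau'_v\in\{\pm1\}$ to every vertex of a finite graph $G=(V,E)$. With $\sigma:=\tau\tau'$, the probability of a configuration is proportional to
\begin{equation}\label{eq:at}
\exp\Big[\sum_{e=uv\in E}J_e(\tau_u\tau_v+\tau'_u\tau'_v)+U_e\,\sigma_u\sigma_v\Big].
\end{equation}
Unless stated otherwise, $G$ is a subgraph of $\Z^2$ and $(J_e,U_e)=(\beta J,\beta U)$ with $\beta,J,U>0$. The case $J=U$ is the four-state Potts model.

Let $|\cdot|$ be the supremum norm, $\Lambda_n:=[-n,n]^2\cap\Z^2$, $\partial\Lambda_n:=\Lambda_n\setminus\Lambda_{n-1}$ and $\Lambda_n(x):=x+\Lambda_n$. We write $\langle\cdot\rangle^{+,+}_{\Lambda_n,\beta}$ for the expectation given $\tau=\tau'=1$ on $\partial\Lambda_n$, and $\langle\cdot\rangle^{+,+}_\beta$ for its limit as $n\to\infty$. The two order parameters define two transition points,
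\[
\beta_c^\sigma:=\inf\{\beta:\langle\sigma_0\rangle_\beta^{+,+}>0\},\qquad
\beta_c^\tau:=\inf\{\beta:\langle\tau_0\rangle_\beta^{+,+}>0\}.
\]
Let $\bsd$ be the self-dual point, given by $\sinh(2\beta J)=e^{-2\beta U}$. Aoun, Dober and Glazman~\cite{ADG24} proved that $\beta_c^\sigma=\beta_c^\tau=\bsd$ when $J\ge U$, and that
\[
\beta_c^\sigma<\bsd<\beta_c^\tau\qquad\text{when }J<U.
\]
Their work leaves open what happens at the two transitions. Both are expected to be continuous and, more precisely, of Ising type; see~\cite{WL74}, \cite[Section~12.9]{Bax82} and~\cite{DG04}. Our main result is that they are continuous.

\begin{theorem}\label{thm:main}
Let $0<J<U$. There exist $c,C>0$ such that, for all $n\ge1$ and $x\ne0$,
\[
\frac cn\le\langle\sigma_0\rangle^{+,+}_{\Lambda_n,\beta_c^\sigma}\le\frac C{n^{c}}
\qquad\text{and}\qquad
\frac c{|x|^{2}}\le\langle\sigma_0\sigma_x\rangle^{+,+}_{\beta_c^\sigma}\le\frac C{|x|^{c}},
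\]
and the same bounds hold for $\tau$ at $\beta_c^\tau$. In particular,
\[
\langle\sigma_0\rangle^{+,+}_{\beta_c^\sigma}=0\qquad\text{and}\qquad\langle\tau_0\rangle^{+,+}_{\beta_c^\tau}=0.
\]
Moreover, the AT model has a unique Gibbs measure at $\beta_c^\sigma$.
\end{theorem}

To our knowledge, all earlier non-perturbative results on the order of the transition concern the self-dual line, where the model maps to a homogeneous six-vertex model~\cite{Fan72}. For $J=U$, continuity is due to Duminil-Copin, Sidoravicius and Tassion~\cite{DST17}. For $J>U$, it follows from the delocalisation of the six-vertex height function~\cite{DKMO24,GL25}; see~\cite{DKLM26,ADHLM26,OAI26} for scaling limits on this line. Constructive renormalisation applies to weakly coupled versions of the model~\cite{GM05}. On the two curves in Theorem~\ref{thm:main}, the six-vertex model is staggered, there is no small parameter, and the critical points are not known explicitly. We do not identify the critical exponents, and we do not treat unequal couplings for $\tau$ and $\tau'$.

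We work with the random-cluster representation (ATRC) of Chayes--Machta~\cite{CM97} and Pfister--Velenik~\cite{PV97}, recalled in Section~\ref{sec:atrc}. It is a pair of percolation configurations $\omega_\tau\subseteq\omega_\sigma$. Its law on $\Lambda$ under boundary conditions $\xi$ is denoted by $\phi^\xi_{\Lambda,\beta}$, with $\xi=0$ for free and $\xi=1$ for wired. The crossing theory of~\cite{DST17,DT20} does not apply to it, because a circuit of $\omega_\sigma$ does not induce the maximal boundary conditions: it wires $\sigma$ but not $\tau$. The main step of the proof is to show that this loss is harmless.

An \emph{$n$-annulus} is a pair $(A,B)$ of connected subsets of $\Z^2$ with
\[
\Lambda_n\subseteq A\subseteq\Lambda_{2n}\qquad\text{and}\qquad\Lambda_{6n}^c\subseteq B\subseteq\Lambda_{5n}^c.
\]
Contract $A$ and $B$ to two vertices $a$ and $b$, and put the couplings $(J_e,U_e)=(0,h)$ on all edges at $a$ or $b$. Let $F_{A,B}(h)$ be the correlation $\langle\sigma_a\sigma_b\rangle$ in this model. We compare it with
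\[
\pi_n(\beta):=\phi^1_{\Lambda_{7n},\beta}(\Lambda_n\xleftrightarrow{\omega_\sigma}\partial\Lambda_{7n}).
\]

\begin{proposition}\label{prop:key}
Fix $0<J<U$. There exists $\beta_0\in(0,\beta_c^\sigma)$ with the following property. For all $h,\varepsilon>0$, there exist $\delta>0$ and $n_0$ such that, for all $\beta\in[\beta_0,\beta_c^\sigma]$, all $n\ge n_0$ and every $n$-annulus $(A,B)$,
\[
F_{A,B}(h)\le\delta\ \Longrightarrow\ \pi_n(\beta)<\varepsilon,
\qquad\qquad
\pi_n(\beta)\ge1-\delta\ \Longrightarrow\ F_{A,B}(h)>1-\varepsilon.
\]
\end{proposition}

No regularity of $A$ or $B$ is assumed, so we may take them to be bounded by random circuits. The reason behind the proposition is that $J\le U$ is equivalent to the inequality $\mathsf c\ge\mathsf a+\mathsf b$ between the weights of the staggered six-vertex model. Under this inequality, the Lee--Yang theorem~\cite{LY52} holds for the product of $\sigma$ with the Kramers--Wannier dual of $\tau$.

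Several of the ideas have earlier sources. Circle theorems for ice-type models go back to Suzuki and Fisher~\cite{SF71}, and we prove the version that we need by Asano's method~\cite{Asa70}. Analyticity in a boundary field is a classical tool for the Ising model~\cite{MMP84}, and weak boundary fields are used to compare free and wired conditions in~\cite{Bod05,GKPPS26}. Circuits of plus spins appear in Werner's proof of continuity for the planar Ising model~\cite{Wer09} and in~\cite{GP23,ADG24,GL25}. The interpolation in Section~\ref{sec:key} is in the spirit of Aizenman and Grimmett~\cite{AG91}. We also rely on the RSW theorem of K\"ohler-Schindler and Tassion~\cite{KT23} and on the exponential decay of $\omega_\tau$ proved in~\cite{ADG24}.

Theorem~\ref{thm:main} is derived from the following box-crossing property.

\begin{theorem}\label{thm:rsw}
Let $0<J<U$, $\bullet\in\{\sigma,\tau\}$ and $\rho,\kappa>0$. There exists $c>0$ such that, for all large $n$ and all boundary conditions $\xi$ on $Q=[-\kappa n,(\rho+\kappa)n]\times[-\kappa n,(1+\kappa)n]$,
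\[
c\le\phi^\xi_{Q,\beta_c^\bullet}\big(\omega_\bullet\text{ crosses }[0,\rho n]\times[0,n]\text{ horizontally}\big)\le1-c.
\]
\end{theorem}

The last result rules out first-order transitions in the whole regime, including the region between the two curves. Part~(i) was proved on the self-dual line by Dober, Glazman and Ott~\cite{DGO25}.

\begin{theorem}\label{thm:unique}
Set $\beta=1$. The following holds on $\{(J,U):0<J<U\}$:
\begin{enumerate}[label=(\roman*)]
\item the free and wired infinite-volume ATRC measures coincide;
\item the pressure is continuously differentiable;
\item the order parameters $\langle\sigma_0\rangle^{+,+}$ and $\langle\tau_0\rangle^{+,+}$ are continuous.
\end{enumerate}
\end{theorem}

\paragraph{Organisation of the article.}
Section~\ref{sec:deduction} recalls the ATRC and deduces Theorems~\ref{thm:main} and~\ref{thm:rsw} from Proposition~\ref{prop:key}. Section~\ref{sec:ly} contains the circle theorem. We use it in Section~\ref{sec:mixing} to show that boundary conditions have a subexponential effect, and in Section~\ref{sec:rigid} to show that the strength of a boundary field is irrelevant. Proposition~\ref{prop:key} is proved in Section~\ref{sec:key} and Theorem~\ref{thm:unique} in Section~\ref{sec:unique}. Two standard lemmata are proved in the appendix.

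\section{From Proposition~\ref{prop:key} to Theorems~\ref{thm:main} and~\ref{thm:rsw}}
\label{sec:deduction}

Until the end of Section~\ref{sec:key}, we fix $0<J<U$ and write $\beta_c:=\beta_c^\sigma$.

\subsection{The ATRC and required input}
\label{sec:atrc}

\paragraph{Definition.}
Give each edge $e$ of a finite graph three weights $w_e^{00},w_e^{01},w_e^{11}\ge0$, not all zero. The ATRC is the probability measure on pairs of edge sets $\omega_\tau\subseteq\omega_\sigma$ proportional to
\begin{equation}\label{eq:atrc}
2^{k(\omega_\tau)+k(\omega_\sigma)}\prod_e w_e^{\omega_\tau(e)\,\omega_\sigma(e)},
\end{equation}
where $k$ counts clusters. Couplings $0\le J_e\le U_e$ correspond to
\begin{equation}\label{eq:weights}
(w_e^{00},w_e^{01},w_e^{11})\propto\big(1,\ e^{2(U_e-J_e)}-1,\ 2e^{2U_e}\sinh 2J_e\big).
\end{equation}
Independent uniform signs on the clusters of $\omega_\tau$ and of $\omega_\sigma$ then produce the spins $\tau$ and $\sigma$ of~\eqref{eq:at}; see~\cite{PV97}. The words \emph{open}, \emph{closed}, \emph{connected} and the symbol $\lra$ refer to $\omega_\sigma$ unless $\omega_\tau$ is mentioned. We write $\Circ(n,N)$ for the event that an open circuit in $\Lambda_N\setminus\Lambda_n$ surrounds $\Lambda_n$.

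\paragraph{Monotonicity.}
Boundary conditions $\xi$ are a pair of partitions of the boundary, used to count the clusters of $\omega_\tau$ and of $\omega_\sigma$. The three states of an edge are totally ordered and $k$ is supermodular, so~\eqref{eq:atrc} satisfies the FKG lattice condition. We use without further comment the FKG inequality, the domain Markov property, monotonicity in $\xi$ and in $\beta$, and finite energy; see~\cite[Section~2.1]{ADG24}. The infinite-volume limits are denoted by $\phi^0_\beta$ and $\phi^1_\beta$. Since a closed edge is absent from both configurations, we have:
\begin{equation}\label{eq:free}\tag{Free}
\parbox{0.8\textwidth}{given the set of all vertices connected to a fixed set, the configuration on the remaining vertices has the free law.}
\end{equation}

In the variables $(\tau,\sigma)$, all interactions in~\eqref{eq:at} are ferromagnetic. By the GKS inequality~\cite{KS68}, correlations therefore increase with each interaction. The next lemma is a form of~\cite[Theorem~4]{GP23}; see Appendix~\ref{app}.

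\begin{lemma}\label{lem:spinfkg}
On any finite graph with $J_e,U_e\ge0$, the law of $\sigma$ satisfies the FKG lattice condition.
\end{lemma}

\paragraph{Duality.}
On a connected plane graph, Euler's formula reads
\begin{equation}\label{eq:euler}
k(\omega)=k(\omega^*)-|\omega|+|V|-1.
\end{equation}
Hence $(\omega_\sigma^*,\omega_\tau^*)$ is an ATRC on the dual graph, with weights $(w^{11}/4,\,w^{01}/2,\,w^{00})$. For $\beta=1$, this defines an involution $(J,U)\mapsto(J^*,U^*)$ of $\{0<J<U\}$. It exchanges the free and wired measures.

\paragraph{Input.}
We use Theorems~1 and~2, Proposition~1.1 and Appendix~A of~\cite{ADG24} in the following form.

\begin{proposition}[\cite{ADG24}]\label{prop:adg}
Let $0<J<U$.
\begin{enumerate}[label=(\alph*)]
\item One has $\beta_c^\sigma<\bsd<\beta_c^\tau$, and there exists $c_0>0$ such that
\begin{equation}\label{eq:decay}
\phi^1_{\Lambda_n,\beta}(0\xleftrightarrow{\omega_\tau}\partial\Lambda_n)\le e^{-c_0n}\qquad\text{for all }\beta\le\bsd,\ n\ge0.
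\end{equation}
\item For $\bullet\in\{\sigma,\tau\}$ and $\beta<\beta_c^\bullet$, the probability $\phi^1_{\Lambda_{2n},\beta}(0\xleftrightarrow{\omega_\bullet}\partial\Lambda_n)$ decays exponentially.
\item Duality exchanges the curves $\{\beta_c^\sigma=1\}$ and $\{\beta_c^\tau=1\}$, exchanges the regions $\{\beta_c^\sigma>1\}$ and $\{\beta_c^\tau<1\}$, and preserves the region between the curves.
\end{enumerate}
\end{proposition}

Let $\mathcal C(m,n)$ be the event that $[-m,m]\times[-n,n]$ is crossed horizontally.

\begin{proposition}[{\cite[Theorem~1]{KT23}}]\label{prop:kt}
For every $\rho\ge1$, there is an increasing homeomorphism $\psi_\rho$ of $[0,1]$ such that $\mathbb P[\mathcal C(\rho n,n)]\ge\psi_\rho(\mathbb P[\mathcal C(n,\rho n)])$ for all $n\ge 1$ and every positively associated bond percolation measure $\mathbb P$ invariant under the symmetries of $\Z^2$.
\end{proposition}

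We also need the usual finite-size criterion; see Appendix~\ref{app}.

\begin{lemma}\label{lem:fs}
For every integer $K\ge2$, there exist $\delta_K,c_K,C_K>0$, independent of $\beta,J,U$, such that the following holds. Let $\mathcal E(n,N)$ denote either $\{\Lambda_n\lra\partial\Lambda_N\}$ or $\Circ(n,N)^c$, for $\omega_\sigma$ or for $\omega_\tau$. If $\phi^\xi_{\Lambda_{Kn},\beta}(\mathcal E(n,Kn))<\delta_K$ for some $n\ge1$ and all $\xi$, then
\[
\phi_\beta^i(\mathcal E(n,N))\le C_Ke^{-c_KN/n}\qquad\text{for all }N>n,\ i\in\{0,1\}.
\]
\end{lemma}

The assumption of this lemma is an open condition on $\beta$, so it fails for $\omega_\sigma$ at $\beta_c$. Thus, for all $n$ and $K$,
\begin{equation}\label{eq:crit}
\phi^1_{\Lambda_{Kn},\beta_c}(\Lambda_n\lra\partial\Lambda_{Kn})\ge\delta_K
\qquad\text{and}\qquad
\phi^0_{\Lambda_{Kn},\beta_c}(\Circ(n,Kn))\le1-\delta_K.
\end{equation}
Finally, we record a way of turning connections into circuits.

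\begin{lemma}\label{lem:chain}
Let $u,v\in[-4n,4n]^2$ be two vertices, or two dual vertices, with $|u-v|\ge n$. There are symmetries $g_1,\dots,g_{160}$ of $\Z^2$ such that $g_i(\Lambda_{7n})\subseteq\Lambda_{200n}\setminus\Lambda_{2n}$ and the segments $g_i([u,v])$, joined end to end, form a closed polygon winding once around the origin.
\end{lemma}

\begin{proof}
Let $\ell:=|u-v|\in[n,8n]$. The segment $[u,v]$, followed by its reflection in a suitable horizontal or vertical line through $v$, makes a step of length $2\ell$ along an axis. Go around a square of side $40\ell$, centred within distance $1$ of the origin, in $80$ such steps.
\end{proof}

\subsection{Open crossings under free boundary conditions}

Take $\beta_0$ from Proposition~\ref{prop:key} and set $h:=\beta_0U$. Define
\[
\pi_n^0(\beta):=\phi^0_\beta(\Lambda_{2n}\lra\partial\Lambda_{5n}).
\]

\begin{lemma}\label{lem:spincircuits}
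There exists $C$ such that, for all $\beta\ge\beta_0$ and all large $n$, some $n$-annulus satisfies $F_{A,B}(h)\le C\pi_n^0(\beta)$.
\end{lemma}

\begin{proof}
Given $\sigma$, take $\Lambda_n$, add every vertex joined to it by a path whose vertices outside $\Lambda_n$ all have $\sigma=-1$, and then add all neighbours of the resulting set. Call the outcome $A(\sigma)$. Define $B(\sigma)$ in the same way, starting from $\Lambda_{6n}^c$. Both sets are connected, each is determined by the spins on it, and $\sigma=+1$ on their inner boundaries. The events
\[
\mathcal I:=\{A(\sigma)\subseteq\Lambda_{2n}\}\qquad\text{and}\qquad\mathcal O:=\{B(\sigma)\subseteq\Lambda_{5n}^c\}
\]
are increasing in $\sigma$, and depend on the spins in $\Lambda_{2n}$ and in $\Lambda_{6n}\setminus\Lambda_{5n}$, respectively.

Under the free infinite-volume AT measure, consider the edges with $\sigma=-1$ at both ends. By Lemma~\ref{lem:spinfkg}, Proposition~\ref{prop:kt} applies to them. They cross a square with probability at most $1/2$, since a horizontal minus crossing excludes a vertical plus crossing. Hence they cross a rectangle of aspect ratio $\rho$ in the short direction with probability at most $\psi_\rho^{-1}(1/2)<1$. By the FKG inequality, $\mathcal I\cap\mathcal O$ has probability at least a universal constant $2c$. Let $\mathbb P$ be the free AT measure on a box so large that $\mathbb P(\mathcal I\cap\mathcal O)\ge c$, and set
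\[
\Delta:=\mathbb P(\sigma\in\mathcal I,\ \sigma\in\mathcal O)-\mathbb P(-\sigma\in\mathcal I,\ \sigma\in\mathcal O).
\]
When $\Lambda_{2n}\nlra\partial\Lambda_{5n}$, flipping the signs of all open clusters that meet $\Lambda_{2n}$ exchanges the two events. Therefore $\Delta\le\pi_n^0(\beta)$.

For a lower bound, decompose $\Delta$ according to the values $A,B$ of the two sets and the spins $\alpha,\alpha'$ on them. Condition on $\sigma|_B=\alpha'$ and on $\sigma|_A=\sigma_a\alpha$ for some sign $\sigma_a$. The corresponding term of $\Delta$ is the probability of this condition times the conditional mean of $\sigma_a$. In the conditional model, the edges inside $A$ and $B$ only contribute ferromagnetic interactions between the spins $\tau$, and these do not depend on $\sigma_a$. Remove them, and lower the couplings on the edges leaving $A$ and $B$ to $(0,h)$. By the GKS inequality, the conditional mean of $\sigma_a$ is at least $F_{A,B}(h)$. Summing gives $\Delta\ge c\min_{A,B}F_{A,B}(h)$.
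\end{proof}

\begin{lemma}\label{lem:lower}
The lower bound of Theorem~\ref{thm:rsw} holds for $\omega_\sigma$ at $\beta_c$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:spincircuits} and Proposition~\ref{prop:key}, there exists $\delta>0$ such that, for large $n$ and $\beta\in[\beta_0,\beta_c]$,
\[
\pi_n^0(\beta)\le\delta\quad\Longrightarrow\quad\pi_n(\beta)<\delta_7.
\]
For large $n$, we have $\pi_n^0(\beta_0)\le\delta$ by Proposition~\ref{prop:adg}(b), and $\pi_n^0(\beta_c)>\delta$ by~\eqref{eq:crit}. The function $\pi_n^0$ is a supremum of increasing continuous functions, so there is a largest $\beta<\beta_c$ with $\pi_n^0(\beta)\le\delta$. As $\pi_n$ is continuous, a slightly larger $\beta_n<\beta_c$ satisfies both
\[
\pi_n^0(\beta_n)>\delta\qquad\text{and}\qquad\pi_n(\beta_n)<\delta_7.
\]
The first inequality gives $\phi^0_{\beta_n}(\mathcal C(n,5n))\ge\delta/4$. By Proposition~\ref{prop:kt} and the FKG inequality, $\phi^0_{\beta_n}(\Circ(n,4n))\ge2c_1$ for some $c_1>0$ independent of $n$. By the second inequality and Lemma~\ref{lem:fs}, there exists $K\ge5$, independent of $n$, with $\phi^0_{\beta_n}(\Lambda_{4n}\lra\partial\Lambda_{Kn})\le c_1$. Apply~\eqref{eq:free} to the set $\Lambda_{Kn-1}^c$, and then use monotonicity in the domain and in $\beta$. This gives
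\[
\phi^0_{\Lambda_{Kn},\beta_c}(\Circ(n,4n))\ge c_1\qquad\text{for all large }n.
\]
Now cover the horizontal midline of the rectangle in Theorem~\ref{thm:rsw} by a bounded number of translates of $\Lambda_k$, where $k$ is a small multiple of $n$. If all the corresponding translates of $\Circ(k,4k)$ occur, there is no vertical dual crossing. The FKG inequality finishes the proof.
\end{proof}

\subsection{Dual crossings: proof of Theorem~\ref{thm:rsw}}

In this subsection, $\beta=\beta_c$. We start with the boundary conditions that favour dual paths.

\begin{lemma}\label{lem:dualfree}
There exists $c>0$ such that $\phi^0_{\Lambda_{7n}}(\Lambda_{3n}\nlra\partial\Lambda_{4n})\ge c$ for all large $n$.
\end{lemma}

\begin{proof}
Suppose that this probability tends to $0$ along a subsequence. Fix a small $\varepsilon>0$ and let $r:=\lceil\varepsilon n\rceil$. Cover $\partial\Lambda_{3n}$ and $\partial\Lambda_{4n}$ by $O(1/\varepsilon)$ boxes of radius $r$. By the square-root trick, there are $u\in\partial\Lambda_{3n}$ and $v\in\partial\Lambda_{4n}$ such that $\Lambda_r(u)$ is connected to $\Lambda_r(v)$ within $\Lambda_{4n}$ with probability $1-o(1)$.

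Under $\phi^0_{\Lambda_{200n}}$, the images of this event by the symmetries of Lemma~\ref{lem:chain} all occur with probability $1-o(1)$. Let $x$ be a corner of the polygon. By Lemma~\ref{lem:lower}, applied at order $\log(1/\varepsilon)$ separated scales, an open circuit in $\Lambda_{n/2}(x)$ surrounds $\Lambda_r(x)$ with probability at least $1-C\varepsilon^c$. These circuits glue the $160$ paths into a closed walk around the origin. Thus
\[
\phi^0_{\Lambda_{200n}}(\Circ(n,200n))\ge1-160\,C\varepsilon^c-o(1),
\]
which contradicts~\eqref{eq:crit} when $\varepsilon$ is small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rsw}]
The event in Lemma~\ref{lem:dualfree} depends only on the edges of $\Lambda_{4n}\setminus\Lambda_{3n-1}$, and Lemma~\ref{lem:lower} is uniform in the boundary conditions. Hence, for some $c_2>0$ and all large $n$,
\[
\phi^0_{\Lambda_{7n}}\big(\Circ(n,2n),\ \Circ(5n,6n),\ \Lambda_{3n}\nlra\partial\Lambda_{4n}\big)\ge c_2.
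\]
Let $A$ be the set of vertices on or inside the innermost circuit realising $\Circ(n,2n)$. Let $B$ be the set of vertices on or outside the outermost circuit realising $\Circ(5n,6n)$. Then $(A,B)$ is an $n$-annulus. Condition on the two circuits and on all edges inside $A$ and inside $B$. For some value of this information, the circuits are connected with conditional probability at most $1-c_2$.

This conditional probability is the correlation of the spins $\sigma$ on the two circuits, in an AT model on the remaining edges. In that model, $\sigma$ is constant on each circuit and some spins $\tau$ are constrained to agree. Drop the constraints on $\tau$, and lower the couplings on the edges leaving $A$ and $B$ to $(0,h)$. The GKS inequality gives $F_{A,B}(h)\le1-c_2$. By Proposition~\ref{prop:key}, there exists $\delta>0$ such that
\begin{equation}\label{eq:upper}
\pi_n(\beta_c)\le1-\delta\qquad\text{for all large }n.
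\end{equation}
Cover the vertical midline of the rectangle by a bounded number of boxes $\Lambda_k(x)$, where $k$ is a small multiple of $n$. If none of them is connected to $\partial\Lambda_{7k}(x)$, there is no horizontal crossing. So~\eqref{eq:upper} and the FKG inequality give the upper bound for $\omega_\sigma$. The lower bound is Lemma~\ref{lem:lower}. The statement for $\omega_\tau$ at $\beta_c^\tau$ follows by duality and Proposition~\ref{prop:adg}(c).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

We treat $\sigma$ at $\beta_c$; the bounds for $\tau$ are proved in the same way. By Theorem~\ref{thm:rsw}, each of order $\log n$ separated annuli fails to be crossed with conditional probability at least $c$. Hence
\[
\langle\sigma_0\rangle^{+,+}_{\Lambda_n}=\phi^1_{\Lambda_n}(0\lra\partial\Lambda_n)\le Cn^{-c}.
\]
A square of side $n$ is crossed with probability at least $c$, so a union bound gives $\phi^1(0\lra\partial\Lambda_n)\ge c/n$. If $0$ and $x$ are both connected to $\partial\Lambda_{2|x|}$ and $\Circ(|x|,2|x|)$ occurs, then $0\lra x$. The bounds on $\langle\sigma_0\sigma_x\rangle^{+,+}=\phi^1(0\lra x)$ follow.

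Finally, fix arbitrary values of $(\tau,\sigma)$ on $\partial\Lambda_N$. The associated ATRC is $\phi^1_{\Lambda_N}$ conditioned on a decreasing event: no path of $\omega_\tau$ or $\omega_\sigma$ joins boundary vertices at which the corresponding spin differs. So, for fixed $n$, the probability of $\Lambda_n\lra\partial\Lambda_N$ tends to $0$ as $N\to\infty$, uniformly in the boundary values. Off this event, the spins that are not connected to $\partial\Lambda_N$ follow the free AT measure on a graph containing $\Lambda_n$. Letting $n\to\infty$ shows that every Gibbs measure is the free one. \qed

\section{The six-vertex model and a circle theorem}
\label{sec:ly}

\subsection{Zeros in a boundary field}

By~\eqref{eq:weights}, the couplings $(J_e,U_e)=(0,t)$ correspond to the weights $(z,1-z,0)$ with $z=e^{-2t}$. We now let $z$ vary in the open unit disc $\D$.

\begin{proposition}\label{prop:ly}
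Let $G$ be a finite connected plane graph without loops, and let $b$ be a vertex. Give the edges at $b$ the weights $(z,1-z,0)$, and all other edges arbitrary weights as in Section~\ref{sec:atrc}. Let $Z(z)$ be the sum of~\eqref{eq:atrc} over all configurations.
\begin{enumerate}[label=(\roman*)]
\item The polynomial $Z$ has non-negative coefficients, degree at most $\deg b$, and no zeros in $\D$.
\item Let $a\ne b$ be a vertex all of whose edges have $w^{11}_e=0$. For $z\in[0,1)$, let $\widetilde F(z)$ be the probability that $a\lra b$ and that no circuit of $\omega_\tau$ separates $a$ from $b$. Then $(1-\widetilde F)/(1+\widetilde F)$ extends to a holomorphic function on $\D$ of modulus at most $1$.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 1: Six-vertex weights.}
Apply~\eqref{eq:euler} to $\omega_\tau$. Assign independent uniform signs $\sigma$ to the clusters of $\omega_\sigma$, and $\mu$ to those of $\omega_\tau^*$. Summing over the edges gives
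\[
Z=2^{|V|-1}\sum_{\sigma,\mu}\prod_eT_e,\qquad
T_e:=\tfrac12w_e^{11}\,\delta_\sigma+w_e^{00}\,\delta_\mu+w_e^{01}\,\delta_\sigma\delta_\mu.
\]
Here $\delta_\sigma$ indicates that $\sigma$ agrees at the endpoints of $e$, and $\delta_\mu$ that $\mu$ agrees on the two sides of $e$.

A \emph{corner} is an angle between two consecutive edges at a vertex $v$. If it lies in the face $f$, give it the sign $s:=\sigma_v\mu_f$. Each edge touches four corners, which can be numbered so that
\[
\delta_\sigma=\1\{s_1=s_2,\ s_3=s_4\},\qquad\delta_\mu=\1\{s_1=s_4,\ s_2=s_3\}.
\]
Thus $T_e$ is a function of $s_1,\dots,s_4$, and it vanishes unless $s_1s_2s_3s_4=1$. The corners are the edges of a connected plane graph on the vertices and faces of $G$, and the faces of that graph correspond to the edges of $G$. So every $s$ with product $1$ around each edge of $G$ comes from exactly two pairs $(\sigma,\mu)$. Up to a positive constant, $Z=\sum_s\prod_eT_e(s)$.

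For an edge at $b$, we have $T_e=\delta_\mu\,z^{1-\delta_\sigma}$. This proves the claims on the coefficients and the degree. It also shows that all corners at $b$ have the same sign, and by symmetry we may fix this sign to be $+1$.

\textbf{Step 2: One edge.}
Let $P_e:=\sum_sT_e(s)\prod_{i:\,s_i=-1}x_i$. We claim that $P_e\ne0$ when all variables lie in $\D$. For an edge at $b$, only two corners are not fixed, and $P_e$ has the form $1+zxx'$. For any other edge, put $\mathsf a:=w_e^{11}/2$, $\mathsf b:=w_e^{00}$ and $\mathsf c:=\mathsf a+\mathsf b+w_e^{01}>0$. Then
\[
P_e=\mathsf c(1+x_1x_2x_3x_4)+\mathsf a(x_1x_2+x_3x_4)+\mathsf b(x_1x_4+x_2x_3)=P^0+x_4P^1,
\]
where $P^0:=\mathsf c+\mathsf ax_1x_2+\mathsf bx_2x_3$ and $P^1:=\mathsf cx_1x_2x_3+\mathsf ax_3+\mathsf bx_1$. Since $\mathsf c\ge\mathsf a+\mathsf b$, the polynomial $P^0$ has no zeros in $\D^3$. On the unit torus, $P^1=x_1x_2x_3\overline{P^0}$. If $\mathsf c>\mathsf a+\mathsf b$, then $P^1/P^0$ is holomorphic near the closed polydisc, and the maximum principle gives $|P^1|\le|P^0|$ there. By continuity, this also holds for $\mathsf c=\mathsf a+\mathsf b$. The claim follows.

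\textbf{Step 3: Contraction.}
Asano's lemma~\cite{Asa70} states that, if $p_0+p_1x+p_2x'+p_3xx'$ has no zeros in $\D^2$, then $p_0+p_3x$ has none in $\D$. Indeed, set $x=x'$ and consider the product of the two roots. In $\prod_eP_e$, each corner that is not at $b$ is represented by two variables. Contracting every such pair shows that
\[
\sum_s\prod_eT_e(s)\prod_{j:\,s_j=-1}x_j\ne0\qquad\text{whenever $z$ and all $x_j$ lie in $\D$,}
\]
where $j$ runs over the corners. Let all $x_j$ tend to $1$. The limit is not identically zero, so Hurwitz's theorem gives~(i).

For~(ii), keep the variable $x$ of one corner at $a$. Let $Z_\pm$ be the part of the sum in which this corner has sign $\pm1$. Then $Z_+(z)+xZ_-(z)\ne0$ on $\D^2$, so $Z_-/Z_+$ is holomorphic on $\D$ with modulus at most $1$. For $z\in[0,1)$,
\[
\frac{Z_+-Z_-}{Z_++Z_-}=\E[\sigma_a\mu_f\,\sigma_b\mu_g]=\mathbb P(a\lra b,\ f\xleftrightarrow{\omega_\tau^*}g),
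\]
where $f$ and $g$ are faces at $a$ and at $b$. No edge of $\omega_\tau$ touches $a$ or $b$, so the right-hand side equals $\widetilde F(z)$.
\end{proof}

\subsection{From wired boundary conditions to a boundary field}

Let $A,B\subset\Z^2$ be disjoint, non-adjacent connected sets such that $\Z^2\setminus(A\cup B)$ is finite. Contracting them to vertices $a,b$ and removing loops gives a finite connected plane graph. Let $\phi_{A,B}$ be the ATRC on it with couplings $(\beta J,\beta U)$. Let $\phi^{r,t}_{A,B}$ be obtained by using instead $(0,r)$ on the edges at $a$ and $(0,t)$ on the edges at $b$. This measure is stochastically increasing in $r$ and $t$. Set
\[
F_{A,B}(r,t):=\phi_{A,B}^{r,t}(a\lra b)=\langle\sigma_a\sigma_b\rangle,
\]
so that $F_{A,B}(h)=F_{A,B}(h,h)$. When $A=\emptyset$, we write $\phi_B$ and $\phi_B^t$.

\begin{lemma}\label{lem:erode}
Under $\phi_{A,B}$, let $\cA\supseteq A$ and $\cB\supseteq B$ be the sets of vertices connected in $\omega_\tau$ to $A$ and to $B$. Given that they take disjoint non-adjacent values, the edges that are not inside $\cA$ or $\cB$ have law $\phi_{\cA,\cB}^{t_0,t_0}$, where $t_0:=\beta(U-J)>0$.
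\end{lemma}

\begin{proof}
Since $\omega_\tau\subseteq\omega_\sigma$, each of the two sets is connected in both configurations. The edges leaving them are conditioned not to lie in $\omega_\tau$. This leaves them with the weights $(1,e^{2t_0}-1,0)$.
\end{proof}

\section{Boundary conditions have a subexponential effect}
\label{sec:mixing}

For the usual random-cluster model, the next statement fails at a first-order transition.

\begin{proposition}\label{prop:mixing}
Let $\beta\le\bsd$. Uniformly over boundary conditions $\xi,\xi'$ and over events $\mathcal E$ that depend on the edges of $\Lambda_m$,
\[
\phi^\xi_{\Lambda_{3m}}(\mathcal E)\le e^{o(m)}\phi^{\xi'}_{\Lambda_{3m}}(\mathcal E).
\]
\end{proposition}

\begin{proof}
Let $\zeta$ be the event that all edges of $\Lambda_m$ are closed, or the event that they all lie in $\omega_\tau$. We call these the minimal and the maximal case.

\textbf{Step 1: Choice of a domain.}
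The sequence $p_n:=\phi^1_{\Lambda_n}(\zeta)$ is monotone. Changing the boundary conditions on $\partial\Lambda_m$ changes probabilities by a factor at most $e^{Cm}$, so $|\log(p_{2m}/p_{3m})|\le Cm$. With $k:=\lfloor\sqrt m\rfloor$, there is therefore $n\in[2m+k,3m]$ such that
\begin{equation}\label{eq:pigeon}
|\log(p_n/p_{n-k})|\le C\sqrt m.
\end{equation}
Let $\cB$ be the set of vertices connected to $\Lambda_{n-1}^c$ in $\omega_\tau$. By~\eqref{eq:decay}, a vertex of $\Lambda_n$ at distance $d\le k$ from $\partial\Lambda_n$ belongs to $\cB$ with probability at most $e^{-c_0d}$. This holds both under $\phi^1_{\Lambda_n}$ and under $\phi^1_{\Lambda_n}(\cdot\mid\zeta)$. Call a value $B$ of $\cB$ \emph{shallow} if it avoids $\Lambda_{n-k}$ and at most $C_1m$ edges leave it. For large $C_1$ and $m$, the set $\cB$ is shallow with probability at least $1/2$ under both measures.

By Lemma~\ref{lem:erode}, there is a shallow $B$ with $\phi_B^{t_0}(\zeta)\le2p_n$ in the minimal case, and one with $\phi_B^{t_0}(\zeta)\ge p_n/2$ in the maximal case. For $t\in[t_0,\infty]$, the number $\phi_B^t(\zeta)$ lies between $\phi_B^{t_0}(\zeta)$ and $p_{n-k}$. More precisely, $p_{n-k}\le\phi_B^t(\zeta)\le2p_n$ in the minimal case, and $p_n/2\le\phi_B^t(\zeta)\le p_{n-k}$ in the maximal case. Write $q(z):=\phi_B^t(\zeta)$ for $z=e^{-2t}$. By~\eqref{eq:pigeon},
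\begin{equation}\label{eq:flat}
|\log(q(z)/p_n)|\le C\sqrt m\qquad\text{for }z\in[0,e^{-2t_0}].
\end{equation}

\textbf{Step 2: Analytic continuation.}
Imposing $\zeta$ amounts to setting some weights to zero. By Proposition~\ref{prop:ly}(i), $q$ is thus a ratio of two polynomials of degree at most $C_1m$, with non-negative coefficients and without zeros in $\D$. Factorising them shows that $m^{-1}\log(q(z)/q(0))$ is holomorphic on $\D$, with modulus at most $-2C_1\log(1-|z|)$. By~\eqref{eq:flat} and Vitali's theorem, it tends to $0$ at every point of $\D$. Positivity of the coefficients gives $|\log(q(1)/q(z))|\le C_1m\log(1/z)$ for $z\in(0,1)$. Taking $z$ close to $1$, we get
\[
q(1)=e^{o(m)}p_n.
\]
Now $q(1)$ is the probability of $\zeta$ under the free measure on $\Z^2\setminus B\subseteq\Lambda_{3m}$. Hence $\phi^\xi_{\Lambda_{3m}}(\zeta)$ lies between $q(1)$ and $p_n$ for every $\xi$. This proves the proposition for both events $\zeta$.

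\textbf{Step 3: General events.}
The density of $\phi^1_{\Lambda_{3m}}$ with respect to $\phi^\xi_{\Lambda_{3m}}$ is increasing. By the FKG lattice condition, so is its conditional expectation given the configuration $\eta$ on $\Lambda_m$. This conditional expectation equals $\phi^1_{\Lambda_{3m}}(\eta)/\phi^\xi_{\Lambda_{3m}}(\eta)$. Its logarithm is $o(m)$ at the minimal and the maximal $\eta$, and hence at every $\eta$.
\end{proof}

\begin{corollary}\label{cor:subexp}
Uniformly in $\xi$ and in $y\in\Lambda_R$,
\[
\phi^\xi_{\Lambda_{600R},\beta_c}(0\lra y,\ 0\nlra\partial\Lambda_{200R})\ge e^{-o(R)}.
\]
\end{corollary}

\begin{proof}
By Proposition~\ref{prop:mixing}, it suffices to treat $\xi=0$. By~\eqref{eq:free}, the probability is then at least
\[
\phi^0_{\Lambda_{600R}}(\Lambda_{2R}\nlra\partial\Lambda_{200R})\cdot\phi^0_{\Lambda_{2R}}(0\lra y).
\]

Consider the first factor. By~\eqref{eq:crit} with $K=800$, there are dual vertices $u,v$ with $|u-v|\ge R$ that are dual-connected within $[-4R,4R]^2$ with $\phi^0_{\Lambda_{800R}}$-probability at least $cR^{-4}$. The symmetries of Lemma~\ref{lem:chain} satisfy $g_i(\Lambda_{800R})\supseteq\Lambda_{600R}$. So each image of this event has $\phi^0_{\Lambda_{600R}}$-probability at least $cR^{-4}$. By the FKG inequality, the first factor is at least $(cR^{-4})^{160}$.

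For the second factor, \eqref{eq:crit} with $K=12$ and Proposition~\ref{prop:mixing} give $\phi^0(\Lambda_{3n}\lra\partial\Lambda_{4n})\ge e^{-o(n)}$. Hence $\phi^0(u\lra v)\ge e^{-o(n)}$ for some $u,v$ with $\ell:=|u-v|\ge n$. A reflection and the FKG inequality give $\phi^0(0\lra(2\ell,0))\ge e^{-o(\ell)}$. Thus, for each $\varepsilon>0$, there exist $\ell$ and $M$ with $\phi^0_{\Lambda_M}(0\lra(2\ell,0))\ge e^{-\varepsilon\ell}$. For $R\ge M$, we can join $0$ to $y$ by at most $R/\ell$ translates and rotations of this connection and at most $4\ell$ further edges. So the second factor is at least $c(\varepsilon)e^{-\varepsilon R}$.
\end{proof}

\section{The strength of the boundary field is irrelevant}
\label{sec:rigid}

A \emph{generalised $n$-annulus} is a pair of connected sets with $\Lambda_n\subseteq A\subseteq\Lambda_{3n}$ and $\Lambda_{6n}^c\subseteq B\subseteq\Lambda_{4n}^c$.

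\begin{proposition}\label{prop:rigid}
For all $t,t',\varepsilon>0$, there exists $\delta>0$ such that, for all large $n$, all $\beta\le\beta_c$ and every generalised $n$-annulus $(A,B)$,
\[
F_{A,B}(t)\le\delta\ \Longrightarrow\ F_{A,B}(t')\le\varepsilon,\qquad
F_{A,B}(t)\ge1-\delta\ \Longrightarrow\ F_{A,B}(t')\ge1-\varepsilon.
\]
\end{proposition}

To apply Proposition~\ref{prop:ly}(ii), we first have to exclude separating circuits of $\omega_\tau$. These could run along the rough boundary, where~\eqref{eq:decay} gives no information.

\begin{lemma}\label{lem:nocircuit}
The $\phi^{r,t}_{A,B}$-probability that a circuit of $\omega_\tau$ separates $a$ from $b$ tends to $0$ as $n\to\infty$, uniformly in $\beta\le\beta_c$, in $r,t>0$ and in the generalised $n$-annulus $(A,B)$.
\end{lemma}

\begin{proof}
A separating circuit lies in $V:=\Z^2\setminus(A\cup B)$ and meets every lattice path from $A$ to $B$. In particular, its diameter is at least $2n$. Let $k:=\lfloor\sqrt n\rfloor$, and call $x$ \emph{deep} if $\Lambda_k(x)\subseteq V$. By~\eqref{eq:decay}, with probability $1-O(n^2e^{-c_0k})$, no separating circuit contains a deep vertex.

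For $j\in5k\Z\cap[-n,n]$, start at the deep vertex $(\lfloor7n/2\rfloor,j)$ and move to the right through deep vertices as far as possible. Let $x_j$ be the last one. The right side of $Q_j:=\Lambda_k(x_j)$ contains a neighbour of $B$. Join this neighbour to $x_j$ by a path $\gamma_j\subseteq Q_j$ that has at most two vertices at each distance from $\partial Q_j$. Let $\mathcal E_j$ be the event that no vertex of $\gamma_j$ is connected to $Q_j^c$ in $\omega_\tau$. Condition on all edges with no endpoint in $Q_j$. The FKG inequality, finite energy and~\eqref{eq:decay} bound the conditional probability of $\mathcal E_j$ from below by
\[
\prod_{d\ge0}\max(c,1-e^{-c_0d})^2>0.
\]
The boxes $Q_j$ are disjoint and non-adjacent, and their number tends to infinity. So some $\mathcal E_j$ occurs with probability $1-o(1)$. Separating circuits then avoid $\gamma_j$.

The same argument applies when moving to the left, where the boxes are stopped by $A$. The two paths obtained in this way are linked through deep vertices, along two rows and the column $\lfloor7n/2\rfloor$. With probability $1-o(1)$, we have found a path from $A$ to $B$ that avoids every separating circuit, so there is no such circuit.
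\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rigid}]
Take any sequence of generalised annuli whose scales tend to infinity, together with values of $\beta$. Write $F_k$ for the corresponding functions, and let $i\in\{0,1\}$. It suffices to show that $F_k(r,t)\to i$ implies $F_k(r,t')\to i$, since the roles of $a$ and $b$ can then be exchanged.

Fix $r$. By Proposition~\ref{prop:ly}(ii) and Lemma~\ref{lem:nocircuit}, there are holomorphic functions $f_k$ on $\D$ with $|f_k|\le1$ and
\[
f_k(e^{-2s})=\frac{1-F_k(r,s)}{1+F_k(r,s)}+o(1)\qquad\text{for all }s>0.
\]
By Montel's theorem, they form a normal family. Let $f$ be a subsequential limit. If $i=0$, then $f(e^{-2t})=1$, and $f\equiv1$ by the maximum principle. If $i=1$, then $f$ vanishes on $(0,e^{-2t}]$ by monotonicity in $s$, and so $f\equiv0$. In both cases, $F_k(r,t')\to i$.
\end{proof}

\section{Proof of Proposition~\ref{prop:key}}
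\label{sec:key}

Lemma~\ref{lem:erode} and Proposition~\ref{prop:rigid} replace wired boundary conditions by a very weak field. This field acts on the boundary of the random sets $\cA$ and $\cB$, and we have to move it back to $A$ and $B$. The parts of $\cA$ and $\cB$ that protrude into the annulus have exponential tails. By Corollary~\ref{cor:subexp}, the influence of a spin varies only subexponentially with its position. Comparing these two rates gives the result.

\subsection{Choice of scales}
\label{sec:scales}

Consider site percolation on $\Z^2$ with $*$-adjacency, that is, with diagonal neighbours included. Fix its parameter $p>0$ so small that the set $H$, formed by the origin and all sites joined to it by paths of open sites, satisfies $\E\,e^{3|H|}<\infty$.

Call $x\in L\Z^2$ \emph{bad} if $\Lambda_L(x)$ is connected to $\partial\Lambda_{2L}(x)$ in $\omega_\tau$. For $\beta\le\beta_c$, given the edges outside $\Lambda_{2L}(x)$, this has probability at most $9L^2e^{-c_0L}$. By the Liggett--Schonmann--Stacey theorem~\cite{LSS97}, we can fix $L$ so that the bad sites are dominated by site percolation with parameter $p$. This applies in any of our graphs, to the sites $x$ for which $\Lambda_{2L}(x)$ avoids the contracted sets.

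By Corollary~\ref{cor:subexp} and continuity in $\beta$, we can next fix a multiple $R$ of $L$ and $\beta_0\in(0,\beta_c)$ such that
\begin{equation}\label{eq:R}
\phi^\xi_{\Lambda_{600R},\beta}(0\lra y,\ 0\nlra\partial\Lambda_{200R})\ge2e^{-R/L}
\end{equation}
for all $\xi$, all $y\in\Lambda_R$ and all $\beta\in[\beta_0,\beta_c]$.

From now on, $\beta\in[\beta_0,\beta_c]$ and $(A,B)$ is an $n$-annulus with $n$ large. All constants and error terms are uniform in $\beta$, $A$ and $B$. Put
\[
A^+:=A+\Lambda_{600R+2L},\qquad B^+:=B+\Lambda_{600R+2L},
\]
and let $V$ and $V^-$ be the complements of $A\cup B$ and $A^+\cup B^+$. Sample $(\cA,\cB)$ from $\phi_{A^+,B^+}$ as in Lemma~\ref{lem:erode}. Let $S$ be the event that $(\cA,\cB)$ is a generalised $n$-annulus. By~\eqref{eq:decay}, it has probability $1-o(1)$. Monotonicity and Lemma~\ref{lem:erode} give
\begin{equation}\label{eq:eroded}
\pi_n(\beta)\le\phi_{A^+,B^+}(a\lra b)\le\E[F_{\cA,\cB}(t_0)\1_S]+o(1).
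\end{equation}

\begin{lemma}\label{lem:move}
For every $h>0$, there exists $t>0$ such that
\[
\E[F_{\cA,\cB}(t)\1_S]\le F_{A,B}(h)+o(1).
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
Take $t$ from Lemma~\ref{lem:move}, and consider any sequence of $n$-annuli and values of $\beta$ with $n\to\infty$. The number $t_0=\beta(U-J)$ stays between two positive constants, and $F$ is monotone in the field. So Proposition~\ref{prop:rigid} allows us to pass between $t$ and $t_0$.

If $F_{A,B}(h)\to0$, then $F_{\cA,\cB}(t)\1_S\to0$ in probability, by Lemma~\ref{lem:move}. The same then holds for $F_{\cA,\cB}(t_0)\1_S$, and~\eqref{eq:eroded} gives $\pi_n(\beta)\to0$. If $\pi_n(\beta)\to1$, then $F_{\cA,\cB}(t_0)\1_S\to1$ in probability, by~\eqref{eq:eroded}. The same then holds for $F_{\cA,\cB}(t)\1_S$, and Lemma~\ref{lem:move} gives $F_{A,B}(h)\to1$.
\end{proof}

\subsection{Comparison of influences}

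For $\lambda=(\lambda^a,\lambda^b)$ with $\lambda^a,\lambda^b:V\to[0,\infty)$, consider the free AT model on $V$ with two extra spins $\sigma_a,\sigma_b$ and the extra interaction
\[
\sum_{v\in V}(\lambda^a_v\sigma_a+\lambda^b_v\sigma_b)\sigma_v.
\]
Set $M(\lambda):=\langle\sigma_a\sigma_b\rangle$. By the GKS inequality, $M$ is increasing. We study its dependence on $\lambda^b$; the statements for $\lambda^a$ are symmetric. Condition on $\sigma_b=1$, so that $M(\lambda)$ is the mean of $\sigma_a$, and define
\[
I(y):=\Cov(\sigma_a,\sigma_y)\ge0.
\]

\begin{lemma}\label{lem:influence}
There exist $\lambda_*,c_*>0$ such that the following holds when all entries of $\lambda$ are at most $\lambda_*$.
\begin{enumerate}[label=(\roman*)]
\item If $\eta:V\to[0,\infty)$ and $\|\eta\|:=\sum_y\eta_y$, then
\[
e^{-2\|\eta\|}\sum_y\eta_yI(y)\le M(\lambda^a,\lambda^b+\eta)-M(\lambda)\le e^{2\|\eta\|}\sum_y\eta_yI(y).
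\]
\item If $x,y\in V$ are neighbours, then $I(x)\ge c_*I(y)$.
\item If $\Lambda_{600R}(x)\subseteq V$ and $|x-y|\le R$, then $I(x)\ge e^{-R/L}I(y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
With $X:=\sum_y\eta_y\sigma_y$, the difference in~(i) equals $\Cov(\sigma_a,e^X)/\langle e^X\rangle$. The functions $e^{\|\eta\|}X-e^X$ and $e^X-e^{-\|\eta\|}X$ are increasing in $\sigma$. So~(i) follows from Lemma~\ref{lem:spinfkg}.

By the same lemma, $\sigma_a$ and $\sigma_x$ are positively correlated given $\sigma_y$. The law of total covariance therefore gives
\[
I(x)\ge\frac{I(y)\,\Cov(\sigma_x,\sigma_y)}{\mathrm{Var}(\sigma_y)}\ge I(y)\,\Cov(\sigma_x,\sigma_y).
\]
In the associated ATRC, the FKG inequality yields
\[
\Cov(\sigma_x,\sigma_y)=\mathbb P(x\lra y)-\mathbb P(x\lra b)\,\mathbb P(y\lra b)\ge\mathbb P(x\lra y,\ x\nlra b).
\]
Now~(ii) follows from finite energy. If $\lambda_*$ is small, all edges from $\Lambda_{600R}(x)$ to $\{a,b\}$ are closed with probability at least $1/2$. Given this event and the edges outside the box, \eqref{eq:R} applies and gives~(iii).
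\end{proof}

\subsection{Proof of Lemma~\ref{lem:move}}

Let $\partial\cA$ and $\partial\cB$ be the outer vertex boundaries of $\cA$ and $\cB$. On $S$, the GKS inequality gives
\begin{equation}\label{eq:toM}
F_{\cA,\cB}(t)\le M(4t\1_{\partial\cA},4t\1_{\partial\cB}).
\end{equation}

\textbf{Step 1: Domination by independent clusters.}
Call $x\in L\Z^2$ \emph{inner} if $\Lambda_{2L}(x)\subseteq V^-$. Let $X_A$ be the set of $x\in L\Z^2$ such that $\Lambda_{2L}(x)$ meets $A^+$ and $\Lambda_L(x)$ meets $V^-$. Define $X_B$ in the same way.

On $S$, each $v\in\partial\cA$ is the end of a path that starts in $A^+$, continues in $V^-$, and has all edges but the last in $\omega_\tau$. Replace each of its vertices in $V^-$ by a nearest site of $L\Z^2$. The resulting $*$-path starts in $X_A$, and each of its sites is either in $X_A$ or is inner and bad. So $v$ is within distance $L$ of $X_A$, or of a site joined to $X_A$ through bad inner sites. The same holds for $B$.

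Dominate the bad inner sites by site percolation with parameter $p$ on the inner sites. Explore the clusters attached to the points of $X_A$ one at a time, and then those attached to the points of $X_B$. Complete each exploration to an independent cluster, by using fresh variables at the sites examined earlier. With probability $1-o(1)$, all clusters have diameter at most $n$, so those of $X_A$ and of $X_B$ do not interact.

We obtain independent $*$-connected sets $H_x\ni x$, for $x\in X_A\cup X_B$, with $\E\,e^{3|H_x|}\le\E\,e^{3|H|}$. Write $\widehat H_x:=H_x+\Lambda_L$. With probability $1-o(1)$,
\begin{equation}\label{eq:cover}
\partial\cA\subseteq\bigcup_{x\in X_A}\widehat H_x\qquad\text{and}\qquad\partial\cB\subseteq\bigcup_{x\in X_B}\widehat H_x.
\end{equation}
Every $y\in\widehat H_x$ is within distance $2L$ of $V^-$, and hence $\Lambda_{600R}(y)\subseteq V$.

\textbf{Step 2: Replacing the clusters one at a time.}
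For $x\in X_A$, take a shortest lattice path from $x$ to $A$, and let $x'$ be its last vertex before $A$. Do the same for $x\in X_B$. The path from $x$ to $x'$ lies in $V$ and has bounded length. In particular, each vertex equals $x'$ for at most $C_2$ sites $x$.

Let $h'>0$, to be chosen below. Process the sites of $X_A\cup X_B$ in a fixed order. At any stage, let
\[
\lambda^b_v:=4t\cdot\1\{v\in\widehat H_x\text{ for some unprocessed }x\in X_B\}+h'\cdot\#\{\text{processed }x\in X_B:x'=v\},
\]
and define $\lambda^a$ in the same way. We claim that $\E M(\lambda)$ does not decrease when a site is processed. Assume that
\begin{equation}\label{eq:small}
72\,tL^2\le1,\qquad h'\le1,\qquad 4t+C_2h'\le\lambda_*,\qquad C_2h'\le h.
\end{equation}

Consider the step at which $x\in X_B$ is processed; sites of $X_A$ are treated symmetrically. Condition on all clusters other than $H_x$. Let $\lambda^\circ$ be the couplings with the contribution of $x$ omitted, and compute $I$ with respect to $\lambda^\circ$. Any $y\in\widehat H_x$ can be reached from $x$ in at most $|H_x|$ steps of length at most $L$ within $\widehat H_x$. Group these steps $R/L$ at a time. Lemma~\ref{lem:influence}(iii) and~(ii) give
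\[
I(y)\le e^{|H_x|+R/L}I(x)\le Ce^{|H_x|}I(x').
\]
Moreover, $|\widehat H_x|\le9L^2|H_x|$. By Lemma~\ref{lem:influence}(i), the conditional mean of $M(\lambda)-M(\lambda^\circ)$ before the step is at most
\[
\E\big[e^{8t|\widehat H_x|}\cdot4t|\widehat H_x|\cdot Ce^{|H_x|}\big]\,I(x')\le36\,CL^2t\;\E\big[e^{3|H|}\big]\,I(x')=:C_3\,t\,I(x').
\]
After the step, the same lemma gives $M(\lambda)-M(\lambda^\circ)\ge e^{-2}h'I(x')$. The constants $C_2$ and $C_3$ do not depend on $t$. Set $h':=e^2C_3t$, and take $t$ so small that~\eqref{eq:small} holds. This proves the claim.

By~\eqref{eq:toM} and~\eqref{eq:cover}, the initial value of $\E M(\lambda)$ is at least $\E[F_{\cA,\cB}(t)\1_S]-o(1)$. At the end, $\lambda^a$ and $\lambda^b$ are at most $h$, and they are supported on the neighbours of $A$ and of $B$, respectively. So the final value is at most $F_{A,B}(h)$. \qed

\section{Between the two curves: Proof of Theorem~\ref{thm:unique}}
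\label{sec:unique}

In this section, $\beta=1$.

\subsection{A field on a straight boundary}

Assume here that $\beta_c^\sigma<1<\beta_c^\tau$. By Proposition~\ref{prop:adg}(b) and~(c), connections in both $\omega_\tau$ and $\omega_\sigma^*$ decay exponentially, under any boundary conditions at a macroscopic distance.

\begin{lemma}\label{lem:bernoulli}
There exists $p>0$ such that the following holds for every horizontal strip with at least two rows. Let $X$ be the set of vertices in its top and bottom rows that are joined to infinity by an open path with no other vertex in the strip. Under $\phi^0$, the set $X$ dominates a Bernoulli process of density $p$.
\end{lemma}

\begin{proof}
First consider Bernoulli bond percolation on a half-plane. Let $Y\in\{0,1\}^\Z$ record which boundary sites are connected to infinity. By a theorem of van den Berg, H\"aggstr\"om and Kahn~\cite{BHK06}, the cluster of a vertex is positively associated given that it avoids a fixed set. Applying this to a distant boundary contracted to one vertex, we see that $Y$ is positively associated given that it vanishes on any finite set. Liggett and Steif~\cite[Theorem~1.2]{LS06} proved that a stationary process with this property dominates a Bernoulli process of density $\rho$ if $\mathbb P(Y\equiv0\text{ on }[1,k])\le(1-\rho)^k$ for all $k$. By the Peierls argument, this holds with $\rho=1/2$ when the percolation parameter is close to $1$.

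Now tile the two half-planes outside the strip with squares of side $L'$. Call an edge \emph{low} if it joins the strip to one of the two adjacent rows, or if it lies in one of these two rows. Call the bond between two adjacent squares \emph{good} if both squares are crossed in both directions and their union is crossed lengthwise, by open paths without low edges. By exponential decay of $\omega_\sigma^*$ and~\cite{LSS97}, the good bonds dominate Bernoulli percolation with a parameter that tends to $1$ as $L'\to\infty$. Hence, for large $L'$, the squares next to the strip that lie in infinite good clusters dominate a Bernoulli process of density $1/2$.

For such a square, opening $2L'$ low edges puts the $L'$ adjacent vertices of the strip in $X$. These sets of edges can be taken disjoint. By finite energy, the blocks of $L'$ vertices contained in $X$ dominate a Bernoulli process of some density $p'>0$. Choose $p$ with $(1-p)^{L'}=1-p'$.
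\end{proof}

For a rectangle $Q$, add a vertex $b$ outside it, and join $b$ to every vertex of the top and bottom rows by an edge with couplings $(0,t)$. The resulting graph is planar. Denote the ATRC on it by $\nu_{Q,t}$.

\begin{lemma}\label{lem:straight}
For all $t\in(0,\infty]$, every edge $e$ and $\bullet\in\{\sigma,\tau\}$,
\[
\nu_{Q,t}(e\in\omega_\bullet)\to\phi^0(e\in\omega_\bullet)\qquad\text{as }Q\nearrow\Z^2.
\]
\end{lemma}

\begin{proof}
Under $\nu_{Q,t}$, the open edges at $b$ are dominated by a Bernoulli process of density $1-e^{-2t}$. Given these edges, the law on $Q$ has their endpoints wired for $\omega_\sigma$, and no other wiring. Under $\phi^0$, an open circuit surrounds $Q$ almost surely, so the vertices of $X\cap Q$ are connected to each other outside $Q$. If $1-e^{-2t}\le p$, Lemma~\ref{lem:bernoulli} therefore gives
\[
\phi^0_Q\le_{\mathrm{st}}\nu_{Q,t}\le_{\mathrm{st}}\phi^0\qquad\text{on the edges of }Q.
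\]
This proves the lemma for all small $t$.

Let $Z_1(z)$ and $Z_0(z)$ be the parts of the partition function with $e\in\omega_\bullet$ and $e\notin\omega_\bullet$, where $z=e^{-2t}$. Proposition~\ref{prop:ly}(i) applies to $Z_1$, and to $Z_0+\alpha Z_1$ for every $\alpha\ge0$. So $Z_0/Z_1$ is holomorphic on $\D$ and omits $(-\infty,0]$. These functions form a normal family, and they converge to a constant on an interval. Hence they converge to that constant on all of $\D$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:unique}}

\textbf{Part (i).}
If $\beta_c^\sigma\ge1$, then $\omega_\sigma$ does not percolate under $\phi^1$, by Theorem~\ref{thm:main}. So~\eqref{eq:free} gives $\phi^1=\phi^0$. The case $\beta_c^\tau\le1$ follows by duality. It remains to treat the region between the curves, which duality preserves.

Consider the dual of $\nu_{Q,\infty}$. By Lemma~\ref{lem:straight}, its edge marginals converge to those of $\phi^1_{J^*,U^*}$. Let $Q^*$ be the rectangle formed by the unit faces of $Q$. Each vertex in the top and bottom rows of $Q^*$ is joined by one edge to its own triangular face at $b$. In the dual model, these triangular faces are wired together for $\sigma$ and are not wired for $\tau$. Summing over the spin $\tau$ at such a face replaces the couplings of its edge by
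\[
(0,t^*),\qquad t^*:=U^*+\tfrac12\log\cosh2J^*.
\]
Thus the dual measure differs from $\nu_{Q^*,t^*}$, taken at $(J^*,U^*)$, only along the left and right sides.

Let the width of $Q$ grow fast enough compared with its height. By finite energy, with probability $1-o(1)$, on each side of a fixed edge $e$ there are two adjacent columns of $Q^*$ between which all edges are closed. Condition on the outermost such cuts. The law between them is $\nu_{Q',t^*}$ for a rectangle $Q'\subseteq Q^*$ of the same height, and this is dominated by $\nu_{Q^*,t^*}$. Lemma~\ref{lem:straight}, applied at $(J^*,U^*)$, now gives
\[
\phi^1_{J^*,U^*}(e\in\omega_\bullet)\le\phi^0_{J^*,U^*}(e\in\omega_\bullet),\qquad\bullet\in\{\sigma,\tau\}.
\]
Since $\phi^0\le_{\mathrm{st}}\phi^1$, the two measures are equal.

\textbf{Part (ii).}
As a function of $(J,U)$, the probability of an increasing local event is lower semicontinuous under $\phi^0$ and upper semicontinuous under $\phi^1$. By~(i), it is continuous. The partial derivatives of the free finite-volume pressure are affine combinations, with smooth coefficients, of the mean densities of $\omega_\sigma$ and $\omega_\tau$. They are locally bounded and converge to continuous functions. Hence the limiting pressure is continuously differentiable.

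\textbf{Part (iii).}
Each order parameter is the decreasing limit of the continuous functions $\phi^1(0\xleftrightarrow{\omega_\bullet}\partial\Lambda_n)$. It is therefore continuous at the points where it vanishes. At a point where it is positive, Theorem~\ref{thm:main} gives $\beta_c^\bullet<1$. By Proposition~\ref{prop:adg}(b) and~(c), the assumption of Lemma~\ref{lem:fs} then holds for crossings by $\omega_\bullet^*$, at that point and in a neighbourhood of it. If the cluster of $0$ is finite and reaches $\partial\Lambda_n$, it is surrounded by a dual circuit of diameter at least $n$. So the convergence is uniform in this neighbourhood, and the limit is continuous. \qed

\appendix

\section{Proofs of Lemmata~\ref{lem:spinfkg} and~\ref{lem:fs}}
\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:spinfkg}]
For $W\subseteq V$, let $\mathcal Z(W)$ be the average of $\exp(\sum_{uv\subseteq W}2J_{uv}\tau_u\tau_v)$ over uniform $\tau$. With $W:=\{v:\sigma_v=1\}$, the probability of $\sigma$ is proportional to
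\[
\exp\Big(\sum_{uv}U_{uv}\sigma_u\sigma_v\Big)\,\mathcal Z(W)\,\mathcal Z(V\setminus W).
\]
The first factor satisfies the lattice condition, so it suffices to show that $\log\mathcal Z$ is supermodular. Let $u,v\notin W$ be distinct. Let $\langle\cdot\rangle_W$ be the Ising expectation with couplings $2J_e$ inside $W$ and $0$ elsewhere, and put $D_u:=\exp(\sum_{y\in W}2J_{uy}\tau_u\tau_y)$. The two GKS inequalities give
\[
\frac{\mathcal Z(W\cup\{u,v\})}{\mathcal Z(W)}\ge\langle D_uD_v\rangle_W\ge\langle D_u\rangle_W\langle D_v\rangle_W=\frac{\mathcal Z(W\cup\{u\})\,\mathcal Z(W\cup\{v\})}{\mathcal Z(W)^2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:fs}]
We may assume that $N\ge10Kn$. Mark $x\in n\Z^2$ if the translate of $\mathcal E(n,Kn)$ by $x$ occurs. The event $\mathcal E(n,N)$ provides a primal or a dual path across $\Lambda_N\setminus\Lambda_n$. It therefore provides a self-avoiding $*$-path of $m:=\lfloor N/(2n)\rfloor$ marked sites that starts within distance $n$ of the origin. There are at most $9\cdot8^m$ such $*$-paths. Each contains at least $m/(5K)^2$ sites whose boxes $\Lambda_{Kn}(x)$ are disjoint. By the domain Markov property, these sites are all marked with probability at most $\delta_K^{m/(5K)^2}$. Take $\delta_K:=16^{-25K^2}$.
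\end{proof}

\end{document}
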